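\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{conv}[subsubsection]{Convention}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\fB}{\mathfrak B}
\newcommand{\sK}{\mathsf K}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\DT}{\operatorname{DT}}
\newcommand{\rep}{\mathrm{rep}}
\newcommand{\var}{\mathrm{var}}

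\begin{document}

\title{Double point cobordism of orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the rational cobordism group of smooth projective Deligne--Mumford stacks, the cobordisms being the degenerations used in degeneration formulas. The Chern numbers of the fixed loci of finite groups form a complete system of invariants, subject only to the obvious symmetries. It follows that toric stacks generate all orbifolds with abelian stabilizers. We also obtain the rational equivariant cobordism ring of an arbitrary finite group, and a universal formula for the degree $0$ Donaldson--Thomas invariants of orbifolds of dimension three.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Computing by degeneration: the case of varieties}
When a smooth projective variety $X$ degenerates to a transversal union $X_1\cup_DX_2$, many of its enumerative invariants can be recovered from the two pieces. Turning this into a calculation for all $X$ takes three steps.

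\begin{itemize}
\item[Step 1] A degeneration formula, such as those of \cite{Li-deg,Li-Wu}.
\item[Step 2] A description of the linear relations which degenerations impose on varieties, and a list of generators.
\item[Step 3] A direct evaluation on the generators, usually by torus localization.
\end{itemize}

Step 2 is a theorem of Levine and Pandharipande \cite{LP}. They impose the \emph{double point relations}
\begin{equation}\label{E:dpr}
[X]=[X_1]+[X_2]-[\PP(N_{D/X_1}\oplus\cO_D)]
\end{equation}
and show that the quotient is the algebraic cobordism of Levine and Morel \cite{LM}. With rational coefficients, the class of a variety is therefore determined by its Chern numbers, and products of projective spaces form a basis. This proves the formula for degree $0$ Donaldson--Thomas invariants conjectured in \cite{MNOP}, which was also established by J.~Li \cite{Li-DT} and, in the Calabi--Yau case, by Behrend and Fantechi \cite{BF}. Versions with bundles are due to Lee and Pandharipande \cite{LeeP} and to Tzeng \cite{Tzeng,Tzeng2}, who deduced G\"ottsche's conjecture.

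\subsection{The case of orbifolds}
For smooth Deligne--Mumford stacks, Step 1 was carried out in Gromov--Witten theory by Abramovich and Fantechi \cite{AF} and by Chen, Li, Sun and Zhao \cite{CLSZ}, and in Donaldson--Thomas theory by Zhou \cite{Zhou}. Localization is available on toric stacks. This paper supplies Step 2.

The proof for varieties does not carry over. It rests on writing each line bundle as a difference of very ample ones, whereas on an orbifold all sections of a line bundle vanish wherever a stabilizer acts nontrivially on the fiber. Nor can orbifold points be removed one at a time. For instance, on a curve whose stabilizers are $\ZZ/3$ generically and $S_3$ at the special points, the number of special points is even.

\subsection{The covering method}
We pass to a branched cover first, and then degenerate the cover so that the largest stabilizers all move to one component.

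The simplest case shows the mechanism. Let $\mu_r$ act on the coordinate $x$, and consider the family of covers of $[\mathbb A^1/\mu_r]$ given by
$$w^r=x^r+t^r .$$
For $t\neq0$ the cover has $r$ orbifold points. Blow up the origin $w=x=t=0$. The fiber over $t=0$ now has two parts. One is the quotient of the $r$ lines $w=\zeta x$, which are permuted freely, so it is a scheme. The other is the quotient of a Fermat curve, and it carries all the orbifold points.

In general, let $r$ be the largest order of a stabilizer of an $n$-dimensional orbifold $X$, and let $Z$ be the locus where it is attained. We construct a cover of $X$ of degree $r^n$ which degenerates to the union of an orbifold with smaller stabilizers and an orbifold built from the normal bundle of $Z$. Up to contributions of hyperplane sections, the cover is cobordant to $r^n$ copies of $X$. Since $Z$ is a gerbe, its contribution can be handled by the cobordism theory of varieties. An induction on $n$ and $r$ follows.

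\subsection{The structure theorem}
Write $\omega_n$ for the $\QQ$-vector space spanned by $n$-dimensional orbifolds, modulo the relations \eqref{E:dpr}.

\begin{theorem}\label{T:main}
The Chern numbers of fixed loci define an isomorphism
$$\omega_n\ \xrightarrow{\ \sim\ }\ \bigoplus_G\Big(\bigoplus_V \big(R_V^{\,d(V)}\big)^\vee\Big)^{\Aut(G)},
\qquad [X]\longmapsto\Big(p\mapsto\int_{X^G_V}p\Big).$$
\end{theorem}

\subsubsection{Reading the statement}
\begin{enumerate}
\item An orbifold is a smooth proper Deligne--Mumford stack with projective coarse space. Its stabilizers, including the generic one, are arbitrary.
\item $G$ runs over isomorphism classes of finite groups, and $V$ over isomorphism classes of $n$-dimensional representations of $G$. We put $d(V)=\dim V^G$.
\item $X^G$ is the stack of pairs consisting of a point of $X$ and an embedding of $G$ in its stabilizer. The part where $G$ acts on the tangent space of $X$ as $V$ is $X^G_V$. It is smooth of dimension $d(V)$.
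\item On $X^G_V$ one has $T_X=\bigoplus_\rho\rho\otimes T_\rho$, the sum being over irreducible representations. $R_V$ is the polynomial ring on the Chern classes of the bundles $T_\rho$, and $R_V^{\,d}$ is its part of degree $d$.
\item $\Aut(G)$ acts by relabelling representations.
\end{enumerate}

We prove more in Theorem \ref{T:general}. There the orbifolds may carry vector bundles, a torsor under a finite group, and a map to a projective scheme $S$, and the numbers are replaced by cycles on $S$.

\subsection{Consequences}
The first consequence provides the generators needed in Step 3.

\begin{theorem}\label{T:generators}
\begin{enumerate}
\item The space $\omega_n$ is spanned by quotients $[U/G]$ of smooth projective varieties by finite groups.
\item A class in $\omega_n$ is a linear combination of projective toric Deligne--Mumford stacks if and only if its Chern numbers vanish for every nonabelian $G$. In particular this holds for every orbifold with abelian stabilizers.
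\end{enumerate}
\end{theorem}

Next let $\Gamma$ be a finite group. Let $\omega^\Gamma_*$ be the $\QQ$-algebra of smooth projective $\Gamma$-varieties modulo equivariant double point relations. For a subgroup $H$ consider the polynomial ring
$$\mathbb M_H=\QQ[\,x_k\ (k\ge1),\ \ y_{\rho,k}\ (k\geq0)\,],$$
where $\rho$ runs over the nontrivial irreducible representations of $H$. This is the cobordism ring of varieties equipped with a bundle of $H$-representations without invariants: $x_k$ stands for $\PP^k$, and $y_{\rho,k}$ for $\PP^k$ with the bundle $\rho\otimes\cO(1)$.

\begin{theorem}\label{T:equivariant}
For every finite group $\Gamma$, taking fixed loci with their normal bundles gives an isomorphism of rings
$$\omega_*^\Gamma\ \xrightarrow{\ \sim\ }\ \prod_{(H)}\ (\mathbb M_H)^{N_\Gamma(H)},$$
the product being over conjugacy classes of subgroups.
\end{theorem}

Finally let $\DT(X)$ be the series of degree $0$ Donaldson--Thomas invariants, defined in \ref{SS:DT}, and let $M(q)=\prod_{k\geq1}(1-q^k)^{-k}$.

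\begin{theorem}\label{T:DT}
Let $X$ be a three-dimensional orbifold with trivial generic stabilizer.
\begin{enumerate}
\item There are series $F_{G,V,p}(q)$, independent of $X$ and indexed by faithful representations $V$ and monomials $p\in R_V^{\,d(V)}$, such that
$$\DT(X)=\exp\Big(\sum_{G,V,p}F_{G,V,p}(q)\int_{X^G_V}p\Big).$$
\item If only finitely many points $x$ have a nontrivial stabilizer $G_x$, then
$$\DT(X)=M(-q)^{\int_X(c_3-c_1c_2)}\ \prod_x\Phi_{G_x}(q),$$
where $\Phi_G$ depends only on the conjugacy class of $G\subset\GL_3$.
\item If the stabilizers of $X$ are abelian, then $\DT(X)$ is a finite product of rational powers of the series of toric orbifolds.
\end{enumerate}
\end{theorem}

Explicit formulas in the toric Calabi--Yau setting can be found in \cite{BCY}. No condition on the canonical bundle is imposed here.

\subsection{The topological approach}
Induction on stabilizers, with normal bundles of fixed loci as invariants, goes back to Conner and Floyd \cite{CF}. Druschel \cite{Druschel} showed that the rational cobordism class of an oriented differentiable orbifold is detected by characteristic numbers of its strata. Theorem \ref{T:main} is an algebraic counterpart of that result. The topological arguments cut out tubular neighborhoods and glue along boundaries. These operations are not available for projective stacks, and the covering method takes their place.

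\subsection{The equivariant approach}
Double point cobordism of varieties with a group action was introduced by C.~L.~Liu \cite{Liu}, who studied generators for finite abelian groups. Haution \cite{Haution} described the algebraic cobordism ring of involutions. We know of no earlier computation for arbitrary finite groups, or for stacks which are not given as quotients by a fixed group.

Two of our tools are borrowed from birational geometry. Cyclic covers branched along general divisors are used as in Kawamata's covering trick \cite{Kawamata}. Blowing up the locus of largest stabilizers is familiar from destackification, see \cite{Bergh}.

\subsection{What remains open}
Our results are rational, and we do not determine the torsion of the integral group. More seriously, Gromov--Witten invariants of nonzero degree are not additive in \eqref{E:dpr}, so Theorem \ref{T:main} does not compute them. In particular we do not settle the speculation of \cite{LP} that all Gromov--Witten classes are tautological. For progress on that question see \cite{ABPZ,MR}.

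\subsection{Outline of the paper}
Section \ref{S:relations} defines the cobordism groups and their invariants. Section \ref{S:varieties} collects what we need about varieties. The covers and their degeneration are constructed in Section \ref{S:covers}. The structure theorem is restated and proved in Section \ref{S:structure}. Theorems \ref{T:generators} and \ref{T:equivariant} are deduced in Section \ref{S:generators}, and Theorem \ref{T:DT} in Section \ref{S:DT}. Appendix \ref{A:stacks} lists standard facts on stacks.

\subsection{Conventions}
We work over $\CC$. Chow groups and cobordism groups have rational coefficients, and intersection theory on stacks is that of \cite{Vistoli}.

Orbifolds have pure dimension, and may be disconnected or empty. An orbifold is \emph{effective} if its generic stabilizers are trivial. A \emph{variety} is an orbifold which is a scheme.

A vector bundle is called \emph{generated} if it is generated by its global sections. Stabilizers then act trivially on its fibers. The projective bundle $\PP(V)$ parametrizes lines in $V$.

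\subsection{Notation}\hfill

\medskip
\noindent
\begin{tabular}{ll}
$\bar X$ & coarse moduli space of $X$\\
$\fB$ & target, recording the extra structure on an orbifold\\
$X^G_t$ & fixed locus of $G$ with type $t$\\
$\gamma_G$, $\gamma$ & Chern cycles for $G$, for all groups\\
$\sZ(V)$ & class of the zero locus of a generated bundle\\
$\sK(X,M)$ & class of an iterated cyclic cover\\
$\Theta(Z,N,A)$ & contribution of a germ\\
$r$ & bound for the orders of stabilizers
\end{tabular}

\section{Double point relations and Chern cycles}\label{S:relations}

In this section we set up the two sides of the structure theorem and the map between them.

\subsection{Double point relations}

\begin{conv}\label{C:target}
A \emph{target} is a stack
$$\fB=S\times B\Gamma\times B\GL_{e_1}\times\dots\times B\GL_{e_l},$$
with $S$ a projective scheme and $\Gamma$ a finite group. An orbifold $X$ over $\fB$ thus comes with a map to $S$, a $\Gamma$-torsor, and vector bundles $E_1,\dots,E_l$. We put $E_0=T_X$.
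\end{conv}

A \emph{combination} is a finite rational linear combination of isomorphism classes of orbifolds over $\fB$ of a given dimension. Disjoint unions are identified with sums.

\begin{definition}
A \emph{double point degeneration} is an orbifold $W$ over $\fB$ with a morphism $\pi:W\to\PP^1$ such that
\begin{enumerate}
\item $X=\pi^{-1}(\infty)$ is a smooth divisor, and
\item $\pi^{-1}(0)=X_1+X_2$ is a sum of two smooth divisors meeting transversally along $D$.
\end{enumerate}
Any of these may be empty. The four \emph{terms} of $W$ are $X,X_1,X_2$ and $\PP(N_{D/X_1}\oplus\cO_D)$, regarded over $\fB$ through their maps to $W$. We write $\omega_n(\fB)$ for the space of $n$-dimensional combinations modulo the resulting relations \eqref{E:dpr}.
\end{definition}

If we admit only orbifolds and degenerations which are representable over $B\Gamma$, we obtain a space $\omega_n^{\rep}(\fB)$. Thus $\omega_n^{\rep}(B\Gamma)=\omega_n^\Gamma$. For trivial $\Gamma$ only varieties are admitted, and we write $\omega^{\var}_n(\fB)$.

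\begin{remark}\label{R:pullback}
If $W$ is a double point degeneration and $W'\to W$ is a smooth morphism of orbifolds, then $W'$ is a double point degeneration, and its terms are the pullbacks of those of $W$. We use this for products with varieties, for projective bundles, and for gerbes.
\end{remark}

\begin{lemma}\label{L:effective}
The terms of a connected double point degeneration $W$ are effective if $W$ is. Otherwise none of their components is effective. Hence discarding noneffective components is a well-defined projection of $\omega_n(\fB)$.
\end{lemma}

\begin{proof}
The generic stabilizer of $W$ is the kernel of the action of the stabilizer of any point on $T_W$. At a general point of $X$ or $X_i$ the morphism $\pi$ is smooth, so the stabilizer acts trivially on the normal direction, and hence on $T_W$. At a general point of the projective bundle the stabilizer is the subgroup of a generic stabilizer of $D$ which acts trivially on $N_{D/X_1}\simeq N_{D/X_2}^\vee$. This is again the kernel of the action on $T_W$.
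\end{proof}

\subsection{Fixed loci and their types}\label{SS:types}
Let $G$ be a finite group. The stack $X^G$ of pairs $(x,\ G\hookrightarrow\Aut(x))$ is smooth, and finite over $X$, see \ref{SS:local}. The group $G$ acts on the pullbacks to $X^G$ of the torsor and of the bundles. We obtain a locally constant conjugacy class of homomorphisms $\phi:G\to\Gamma$, and decompositions
$$E_i=\bigoplus_\rho\rho\otimes E_{i,\rho}\qquad(0\le i\le l).$$
For the trivial representation, $E_{0,1}$ is the tangent bundle of $X^G$.

The \emph{type} $t$ of a component of $X^G$ consists of $\phi$ and the ranks $m_{i,\rho}$ of the $E_{i,\rho}$. Abstractly, a type is any such datum with $\sum_\rho m_{i,\rho}\dim\rho=e_i$, where $e_0=n$. The union $X^G_t$ of the components of type $t$ has dimension $d(t)=m_{0,1}$.

Let $R_t$ be the graded polynomial ring on symbols $c_j(E_{i,\rho})$, for $1\le j\le m_{i,\rho}$. Put
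$$C_t=\bigoplus_k\Hom\big(R_t^{\,k},A_{d(t)-k}(S)\big),\qquad C_n(G)=\bigoplus_tC_t .$$

\begin{definition}
The \emph{Chern cycles} $\gamma_G(X)\in C_n(G)$ assign to $p\in R_t$ the pushforward to $S$ of $p\cap[X^G_t]$. We write $\gamma=(\gamma_G)_G$. A combination $\xi$ is \emph{null} if $\gamma(\xi)=0$.
\end{definition}

The group $\Aut(G)$ acts on $X^G$ over $X$, and on $C_n(G)$ by the corresponding relabelling. So $\gamma_G(X)$ is invariant. For a variety only the trivial group contributes to $\gamma$.

\begin{proposition}\label{P:additive}
The map $\gamma_G$ respects the double point relations.
\end{proposition}

\begin{proof}
Fix a degeneration $W$, a type $t$ and $p\in R_t$. The four terms are representable over $W$, so their fixed loci map to $W^G$. We compare their contributions in the Chow group of one component $W'$ of $W^G$.

For a virtual bundle $V$ of $G$-representations, let $p(V)$ be the value of $p$ with $V$ in place of $E_0$. We take it to be zero if the resulting type is not $t$. Let $T=T_W$ and $L_i=\cO(X_i)$. As $L_1\otimes L_2=\pi^*\cO(1)$, the group $G$ acts on $L_1$ and $L_2$ over $W'$ by inverse characters. The bundle $P=\PP(N_{D/X_1}\oplus\cO)$ has two disjoint sections, with normal bundles $L_1|_D$ and $L_2|_D$.

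Suppose the characters are nontrivial. The equations of $X_1$ and $X_2$ then vanish on $W'$, so $W'$ lies over $D$. Thus $X$ contributes nothing and $X_i$ contributes $p(T-L_i)$. The fixed locus of $P$ over $W'$ consists of the two sections, which contribute $p(T-L_2)$ and $p(T-L_1)$. The relation holds.

Suppose the characters are trivial. Taking invariants is exact, so $X$, $X_1$, $X_2$ and $D$ are transversal to $W'$. Let $x_i=c_1(L_i)$. Define a polynomial $h$ with coefficients in $A^*(W')$ by $h(c_1(L))=p(T-L_1-L_2+L)$, for a variable line bundle $L$ with trivial action. Then $X_1$ contributes $x_1h(x_2)$ and $X_2$ contributes $x_2h(x_1)$. On $X$ both $L_i$ are trivial, so $X$ contributes $(x_1+x_2)h(0)$.

Write $h(y)=h(0)+y\tilde h(y)$. The first Chern class of $T_{P/D}$ is the sum of the two sections. Therefore $P$ contributes
$$x_1x_2\big(\tilde h(x_1)+\tilde h(x_2)\big)=x_2h(x_1)+x_1h(x_2)-(x_1+x_2)h(0),$$
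as required.
\end{proof}

\subsection{Adding a polarization}
Our constructions depend on a choice of ample line bundles. The following device allows us to make this choice without losing nullity. For $1\le j\le n+1$ put $\epsilon_j=(-1)^{j-1}\binom{n+1}{j}$. Every polynomial $f$ of degree at most $n$ satisfies
\begin{equation}\label{E:interpolation}
\sum_j\epsilon_jf(j)=f(0).
\end{equation}
Let $\xi=\sum a_i[X_i]$ have dimension at most $n$, repetitions among the $X_i$ being allowed. Given generated line bundles $A_i$ on $X_i$, put
$$\xi^A=\sum_{i,j}a_i\epsilon_j\,[X_i,A_i^{\,j}].$$
This is a combination over $\fB\times B\GG_m$. Forgetting the line bundle gives back $\xi$.

\begin{lemma}\label{L:interpolation}
If $\xi$ is null, so is $\xi^A$.
\end{lemma}

\begin{proof}
Stabilizers act trivially on $A_i$, so $\gamma(X_i,A_i^{\,j})$ is a polynomial in $j$ of degree at most $n$. By \eqref{E:interpolation} we have $\gamma(\xi^A)=\sum a_i\gamma(X_i,\cO)=0$.
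\end{proof}

\section{Varieties}\label{S:varieties}

\subsection{Algebraic cobordism}
We use one result from the theory of algebraic cobordism. It combines the identification of double point cobordism with algebraic cobordism \cite[Theorem 1]{LP} and the rational computation of the latter \cite[Theorem 4.1.28]{LM}.

\begin{theorem}[Levine--Morel, Levine--Pandharipande]\label{T:LP}
For every projective scheme $S$, the map
$$\gamma:\omega_n^{\var}(S)\longrightarrow\bigoplus_k\Hom\big(\QQ[c_1,\dots,c_n]^k,A_{n-k}(S)\big)$$
is an isomorphism.
\end{theorem}

\subsection{Varieties with bundles}
The next statement is essentially contained in \cite{LeeP,Tzeng2}. We give the argument because we must keep track of global generation.

\begin{proposition}\label{P:varieties}
Let $\fB=S\times\prod_iB\GL_{e_i}$.
\begin{enumerate}
\item Let $\eta$ be a null combination of varieties over $\fB$. Suppose that the bundles $E_i$, for $i$ in some set $I$, are generated on all these varieties. Then $\eta$ is a linear combination of double point relations whose total spaces are varieties on which the $E_i$, $i\in I$, are generated.
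\item The map $\gamma:\omega_n^{\var}(\fB)\to C_n(1)$ is an isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) On each variety choose a generated line bundle $A$ such that all $E_i\otimes A$, $i\geq 1$, are generated. By Lemma \ref{L:interpolation} we may replace $\eta$ by $\eta^A$, and so regard $A$ as part of the structure. Put $E_i'=E_i$ for $i\in I$, and $E_i'=E_i\otimes A$ otherwise. Choose the same large number of generating sections for $A$ and for each $E'_i$, on all the varieties. They define maps to a fixed product $\Gr$ of Grassmannians.

A cycle class on $S\times\Gr$ vanishes if its products with all polynomials in the Chern classes of the universal quotients push forward to zero on $S$, see \cite[\S14.6]{Fulton}. Hence $\eta$ is null as a combination over $S\times\Gr$. By Theorem \ref{T:LP} it is a combination of double point relations over $S\times\Gr$. On their total spaces the universal quotients define generated bundles $A$ and $E_i'$, and hence the required bundles $E_i$.

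(2) Injectivity follows from (1). For surjectivity, let $\lambda$ be a family of partitions $\lambda_{i1}\ge\dots\ge\lambda_{ie_i}\ge0$, and let $m_\lambda$ be the corresponding product of monomial symmetric functions in the Chern roots of the $E_i$. Equip $\PP_\lambda=\prod_{i,j}\PP^{\lambda_{ij}}$ with the bundles $E_i=\bigoplus_j\cO_{ij}(1)$. On $\PP_\lambda$ the class $m_\lambda$ is that of a point, and $m_{\lambda'}=0$ for every other $\lambda'$ with $|\lambda'|\ge|\lambda|$.

Let $Y$ be a variety over $S$ of dimension $n-|\lambda|$, and $p$ a polynomial in the Chern classes of the tangent bundle. Then $\gamma(Y\times\PP_\lambda)$ takes the value $\gamma(Y)(p)$ on $m_\lambda p$, and vanishes on $m_{\lambda'}p$ for the $\lambda'$ above. By Theorem \ref{T:LP} the values $\gamma(Y)(p)$ can be prescribed at will, using combinations. Descending induction on $|\lambda|$ gives surjectivity.
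\end{proof}

\begin{remark}\label{R:basis}
When $S$ is a point, the proof shows that the $Y\times\PP_\lambda$, with $Y$ a product of projective spaces, form a basis. This justifies the description of $\mathbb M_H$ in the introduction.
\end{remark}

\section{Cyclic covers and their degenerations}\label{S:covers}

\begin{conv}
In this section we fix a target $\fB$ and integers $n\geq0$, $r\ge1$.
\end{conv}

\subsection{Zero loci}
A general section of a generated vector bundle on an orbifold is transversal to the zero section, see \ref{SS:transversality}.

\begin{lemma}\label{L:zero}
\begin{enumerate}
\item Let $V$ be a generated bundle on an orbifold $X$ over $\fB$. The class $\sZ(V)\in\omega_*(\fB)$ of the zero locus of a transversal section does not depend on the section.
\item If $V$ is a generated bundle on a double point degeneration $W$, then the classes $\sZ(V)$ formed on its four terms satisfy \eqref{E:dpr}.
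\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given transversal sections $s$ and $s'$, consider the section $t_0^2s+t_0t_1s''+t_1^2s'$ of $V\boxtimes\cO(2)$ on $X\times\PP^1$, with $s''$ general. It is transversal where $t_0t_1=0$ by assumption, and elsewhere by generality. Its zero locus is a double point degeneration with $X_2$ empty, joining the two given zero loci.

(2) A general section is transversal on each of $W,X,X_1,X_2$ and $D$. Its zero locus is a double point degeneration, whose terms are the zero loci on the terms of $W$.
\end{proof}

\subsection{Iterated cyclic covers}
Call a line bundle $M$ on an orbifold $X$ \emph{$r$-generated} if $M^r$ is generated. The bundle $\PP(M\oplus\cO)$ has homogeneous coordinates $w\in H^0(\cO(1)\otimes M)$ and $v\in H^0(\cO(1))$. If $M$ is $r$-generated, then $(\cO(1)\otimes M)^r$ is generated by $w^r$ and the sections $bv^r$ with $b\in H^0(M^r)$.

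\begin{definition}
Let $M$ be $r$-generated. On the $n$-fold fiber product of $\PP(M\oplus\cO)$ over $X$, put
$$\sK(X,M)=\sZ\Big(\bigoplus_{k=1}^n(\cO_k(1)\otimes M)^r\Big)\ \in\ \omega_{\dim X}(\fB).$$
\end{definition}

The number of factors is $n$ whatever the dimension of $X$. For general $b_1,\dots,b_n\in H^0(M^r)$ the divisors $b_k=0$ are smooth with normal crossings. So $\sK(X,M)$ is represented by the substack
$$w_1^r=b_1,\ \dots,\ w_n^r=b_n$$
of the total space of $M^{\oplus n}$. We call it a \emph{standard cover}. It is representable and finite of degree $r^n$ over $X$.

\begin{lemma}\label{L:cover}
\begin{enumerate}
\item If $M$ is $r$-generated on a double point degeneration, the classes $\sK(\,\cdot\,,M)$ of its terms satisfy \eqref{E:dpr}.
\item Let $D\subset X$ be a closed substack of dimension less than $n$. In a general standard cover, the stabilizer of any point over $x\in D$ is contained in the kernel of the action of $\Aut(x)$ on $M_x$.
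\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Remark \ref{R:pullback} and Lemma \ref{L:zero}. For (2), the $n$ general sections $b_k$ have no common zero on $D$. At a point over $x$ some $w_k$ is therefore a nonzero vector of $M_x$, and the stabilizer fixes it.
\end{proof}

When $M$ itself is generated, the cover is a multiple of $X$ up to hyperplane sections.

\begin{proposition}\label{P:degree}
Fix $m$. There are combinations $T_k$ of $k$-dimensional varieties, $1\le k\le m$, such that
$$\sK(X,A)=r^n[X]+\sum_{k=1}^mT_k\times\sZ(A^{\oplus k})$$
for every orbifold $X$ over any target, and every line bundle $A$ on $X$ generated by $m+1$ sections.
\end{proposition}

\begin{proof}
Let $C\to\PP^m$ be a standard cover for $\cO(1)$. By Theorem \ref{T:LP}, the space $\omega^{\var}_m(\PP^m)$ is spanned by products of $k$-dimensional varieties with linear subspaces $\PP^{m-k}$. Comparing degrees, we get
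$$[C]=r^n[\PP^m]+\sum_{k\ge1}T_k\times[\PP^{m-k}].$$
This identity is a consequence of finitely many double point relations over $\PP^m$.

The sections of $A$ define a morphism $X\to\PP^m$. Translate all the varieties involved by one general automorphism of $\PP^m$. By \ref{SS:transversality}, the total spaces of the relations, their terms and their double loci become transversal to $X$, as do $C$ and the linear subspaces. Taking fiber products with $X$ then gives double point relations of orbifolds. The pullback of $C$ represents $\sK(X,A)$, and that of $\PP^{m-k}$ represents $\sZ(A^{\oplus k})$.
\end{proof}

\begin{lemma}\label{L:sections}
Let $A$ be a generated line bundle on an orbifold $X$ of dimension at most $n$, and let $k\ge1$. Then
$$\sum_j\epsilon_j\,\gamma\big(\sZ((A^j)^{\oplus k})\big)=0.$$
\end{lemma}

\begin{proof}
Let $Y$ be the zero locus of a transversal section of $(A^j)^{\oplus k}$. Stabilizers act trivially on $A$, so the section remains transversal on $X^G$, where it cuts out $Y^G$. Moreover $T_Y=T_X-kA^j$ in $K$-theory. Each Chern cycle of $Y$ is thus the pushforward from $X^G$ of $(j\,c_1(A))^k$ times a class which is polynomial in $j\,c_1(A)$. It is a polynomial in $j$ of degree at most $n$ vanishing at $0$. Apply \eqref{E:interpolation}.
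\end{proof}

\subsection{Germs}\label{SS:germs}

\begin{definition}
A \emph{germ} $(Z,N)$ consists of an orbifold $Z$ over $\fB$ all of whose stabilizers have order $r$, and a vector bundle $N$ of rank $n-\dim Z$ whose fibers contain no nonzero invariant vector. A \emph{polarization} of the germ is a generated line bundle $A$ on $Z$ such that $A\otimes\cO(1)$ is $r$-generated on $\PP(N\oplus\cO)$.
\end{definition}

For a polarized germ let $D=\PP(N)\subset\PP(N\oplus\cO)$ and $M=A\otimes\cO(1)$. Put
$$\Theta(Z,N,A)=\sK\big(\PP(N\oplus\cO),M\big)-\sK\big(\PP_D(\cO(-1)\oplus\cO),M\big)\ \in\omega_n(\fB),$$
where in the second term $M$ is pulled back from $D$. For $G$ of order $r$ we define $\gamma_G(Z,N)\in C_n(G)$ as in \ref{SS:types}, using $Z^G$ and $E_0=T_Z\oplus N$.

\begin{lemma}\label{L:theta}
Let $W$ be a double point degeneration whose stabilizers all have order $r$. Let $N$ be a bundle on $W$ without invariants, which makes the terms into germs. Let $A$ be a generated line bundle such that $A\otimes\cO(1)$ is $r$-generated on $\PP_W(N\oplus\cO)$. Then the values of $\Theta$ on the four terms satisfy \eqref{E:dpr}, and so do the values of $\gamma_G$.
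\end{lemma}

\begin{proof}
For $\Theta$ use Remark \ref{R:pullback} and Lemma \ref{L:cover}(1). For $\gamma_G$ use Proposition \ref{P:additive}, with $N$ added to the list of bundles.
\end{proof}

\subsubsection{Split germs}\label{SSS:split}
Let $G$ have order $r$ and let $t$ be a type. Put
$$\fB_t=S\times\prod_{(i,\rho)\neq(0,1)}B\GL_{m_{i,\rho}} .$$
A variety $Y$ over $\fB_t$ of dimension $d(t)$ has Chern cycles $\gamma(Y)\in C_t$. It also determines a \emph{split germ} $\sigma(Y)$. The orbifold is $Y\times BG$, its torsor is given by $\phi$, and its bundles are
$$N=\bigoplus_{\rho\ne1}\rho\otimes E_{0,\rho},\qquad E_i=\bigoplus_\rho\rho\otimes E_{i,\rho}\quad(i\geq1).$$
An automorphism $\alpha$ of $G$ relabels these data. It produces a variety $\alpha Y$ over $\fB_{\alpha t}$ with $\sigma(\alpha Y)\simeq\sigma(Y)$. Since $(Y\times BG)^G=[Y\times\Aut(G)/G]$, we have
\begin{equation}\label{E:split}
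\gamma_G(\sigma(Y))=\frac1{|G|}\sum_{\alpha\in\Aut(G)}\alpha\,\gamma(Y).
\end{equation}

We say that a line bundle $A$ on $Y$ is \emph{adapted} if $A$ and all the bundles $E_{0,\rho}^\vee\otimes A$, $\rho\neq1$, are generated.

\begin{lemma}\label{L:adapted}
If $A$ is adapted, then $A\otimes\cO(1)$ is $r$-generated on the bundle $\PP(N\oplus\cO)$ over $Y\times BG$. This holds for $Y$ of any dimension.
\end{lemma}

\begin{proof}
The bundle $(N\oplus\cO)\otimes A^{-1}$ is an equivariant subbundle of $V\otimes\cO_Y$ for some representation $V$ of $G$. Hence $A\otimes\cO(1)$ is the pullback of $\cO(1)$ from $[\PP(V)/G]$. On that stack $\cO(r)$ is generated by the norms $\prod_{g\in G}g\ell$ of linear forms $\ell$.
\end{proof}

\subsection{The basic degeneration}
Let $X$ be an $n$-dimensional orbifold over $\fB$ whose stabilizers have order at most $r$. Let $Z$ be the locus where the order is $r$, and $N$ its normal bundle. By \ref{SS:local}, each component of $(Z,N)$ is a germ. The components may have different dimensions, and we extend $\Theta$ and $\gamma_G$ additively. For $G$ of order $r$ we have $X^G=Z^G$, and so
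\begin{equation}\label{E:top}
\gamma_G(X)=\gamma_G(Z,N).
\end{equation}

\begin{proposition}\label{P:basic}
Let $A$ be the pullback of a sufficiently high power of an ample line bundle on $\bar X$. Then $A$ polarizes $(Z,N)$, and
$$\sK(X,A)=[X']+\Theta(Z,N,A),$$
where $X'$ is representable over $X$ and all its stabilizers have order less than $r$.
\end{proposition}

\begin{proof}
Let $W$ be the blowup of $X\times\PP^1$ along $Z\times0$, with exceptional divisor $P=\PP(N\oplus\cO)$. This is a double point degeneration. Its special fiber is the union of $P$ and the blowup $\tilde X$ of $X$ along $Z$, which meet along $D=\PP(N)$. Components of $X$ contained in $Z$ are allowed, and disappear from $\tilde X$.

We claim that $\cO(-rP)$ is generated relative to $\bar X\times\PP^1$. This is clear away from $Z\times0$. \'Etale locally on $\bar X$ near a point of $Z$, write $X=[U/G]$ with $U$ affine and $|G|=r$. The ideal of $U^G\times0$ in $U\times\mathbb A^1$ is generated by a finite-dimensional $G$-stable space of functions. These functions generate $\cO(-P)$ on the blowup of $U\times\mathbb A^1$. Their norms are invariant sections generating $\cO(-rP)$, which proves the claim.

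By Serre's theorem, $M=(A\boxtimes\cO(k))(-P)$ is therefore $r$-generated on $W$, once $A$ is a high enough power and $k$ is large. Its restrictions to $X$, $\tilde X$ and $P$ are $A$, $A(-D)$ and $A\otimes\cO(1)$. In particular $A$ is a polarization. Lemma \ref{L:cover}(1) gives
$$\sK(X,A)=\sK(\tilde X,A(-D))+\Theta(Z,N,A).$$

Let $X'$ be a general standard cover of $\tilde X$ for $A(-D)$. A point $x\in\tilde X$ with stabilizer $G$ of order $r$ lies on $D$, and corresponds to a $G$-stable line in a fiber of $N$. As $N$ has no invariants, $G$ acts nontrivially on this line, and hence on the fiber of $A(-D)$. By Lemma \ref{L:cover}(2), the stabilizers of the points of $X'$ over $x$ are proper subgroups of $G$. The other points of $\tilde X$ already have stabilizers of order less than $r$.
\end{proof}

\section{The structure theorem}\label{S:structure}

\subsection{Statement}
Theorem \ref{T:main} is the case $\fB=\operatorname{Spec}\CC$ of the following.

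\begin{theorem}\label{T:general}
For every target $\fB$, the map
$$\gamma:\omega_n(\fB)\longrightarrow\bigoplus_GC_n(G)^{\Aut(G)}$$
is an isomorphism. The same holds for $\omega_n^{\rep}(\fB)$, if on the right one keeps only the types for which $\phi:G\to\Gamma$ is injective.
\end{theorem}

In \ref{SS:null-germs} we show that $\Theta$ vanishes on null combinations of germs, suitably polarized. Injectivity is proved in \ref{SS:injective} and surjectivity in \ref{SS:surjective}. The representable case is addressed in \ref{SS:rep}.

\subsection{Null combinations of germs}\label{SS:null-germs}

\begin{proposition}\label{P:null-germs}
Let $(Z_i,N_i)$ be connected germs and $a_i$ rational numbers, such that $\sum a_i\gamma_G(Z_i,N_i)=0$ for every $G$ of order $r$. Let $A_i$ be polarizations which are sufficiently high powers of given ample line bundles on $\bar Z_i$. Then
$$\sum_{i,j}a_i\epsilon_j\,\Theta(Z_i,N_i,A_i^{\,j})=0\quad\text{in }\omega_n(\fB).$$
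\end{proposition}

Positive powers of a polarization are polarizations, so the statement makes sense.

\begin{proof}
{\sc Step 1: reduction to split germs.} Let $(Z,N)$ be one of the germs, of dimension $d$ and with stabilizer $G$. It is an \'etale gerbe over the variety $\bar Z$. By \ref{SS:finite} there is a projective scheme $Z'$, finite and surjective over $Z^G$, on which the $\Gamma$-torsor is trivial. The map to $Z^G$ gives an isomorphism $Z'\times_{\bar Z}Z\simeq Z'\times BG$. So the pullback of $(Z,N)$ to a connected $d$-dimensional variety $Y$ over $Z'$ is a split germ.

An ample line bundle on $\bar Z$ stays ample on $Z'$. If $A$ is a high enough power, its products with the duals of the isotypic components of $N$ are generated on $Z'$. Then $A$ and its positive powers are adapted on every such $Y$.

The map $A_*(Z')\to A_*(\bar Z)$ is surjective. By Theorem \ref{T:LP}, so is $\omega^{\var}_d(Z')\to\omega_d^{\var}(\bar Z)$. Hence $[\bar Z]$ differs from a combination of varieties $Y$ as above by double point relations over $\bar Z$. Pull these relations back along $Z\to\bar Z$, together with $N$ and $A^j$. Generation is preserved by pullback, so Lemma \ref{L:theta} applies to them.

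We may therefore replace each germ by a combination of split ones, without changing either $\gamma_G$ or any of the values $\Theta(\,\cdot\,,A^j)$. From now on our combination is $\sum_{G,t}\sigma(\eta_{G,t})$, with one $G$ from each isomorphism class. Here $\eta_{G,t}$ is a combination of varieties over $\fB_t$, each listed with an adapted line bundle $A$. We will not use ampleness again.

{\sc Step 2: averaging.} Replace $\eta_G=\sum_t\eta_{G,t}$ by its average over $\Aut(G)$, carrying the line bundles along. This does not change the isomorphism classes of the polarized germs. Now $\gamma(\eta_G)$ is invariant. The hypothesis and \eqref{E:split} give
$$0=\gamma_G(\sigma(\eta_G))=\frac{|\Aut(G)|}{|G|}\,\gamma(\eta_G),$$
since $\gamma_G$ vanishes on the germs belonging to the other groups of order $r$. Thus each $\eta_{G,t}$ is null. By Lemma \ref{L:interpolation}, so is $\eta^A_{G,t}$.

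{\sc Step 3: cobordism of varieties.} In the list of bundles of $\eta_{G,t}^A$, replace each $E_{0,\rho}$ by $E_{0,\rho}^\vee\otimes A$. The new list is equivalent to the old one, and the combination is still null. By Proposition \ref{P:varieties}(1), $\eta^A_{G,t}$ is a combination of double point relations on whose total spaces $W$ the line bundle is adapted. By Lemma \ref{L:adapted}, each $W\times BG$ satisfies the hypotheses of Lemma \ref{L:theta}. So $\Theta$ vanishes on $\sigma(\eta_{G,t}^A)$.
\end{proof}

\subsection{Injectivity}\label{SS:injective}
Let $\xi=\sum a_i[X_i]$ be a null combination of dimension $n$, whose stabilizers have order at most $r$. We prove that $\xi=0$ in $\omega_n(\fB)$ by induction on $n$, and for fixed $n$ by induction on $r$. For $n<0$ or $r=0$ all the orbifolds are empty.

Let $(Z_i,N_i)$ be the locus of stabilizers of order $r$ in $X_i$, with its normal bundle. By \eqref{E:top}, the components of these loci satisfy the hypothesis of Proposition \ref{P:null-germs}. Choose line bundles $A_i$ coming from $\bar X_i$, so ample that this proposition applies, and that Proposition \ref{P:basic} applies to all their positive powers. Choose $m$ such that every $A_i^{\,j}$ with $j\le n+1$ is generated by $m+1$ sections. We compute
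$$\kappa=\sum_{i,j}a_i\epsilon_j\,\sK(X_i,A_i^{\,j})$$
in two ways.

By Proposition \ref{P:degree},
$$\kappa=r^n\xi+\sum_{k\ge1}\sum_ia_i\ T_k\times\sum_j\epsilon_j\,\sZ\big((A_i^{\,j})^{\oplus k}\big).$$
The innermost sums are null by Lemma \ref{L:sections}, and have dimension less than $n$. They vanish by induction, so $\kappa=r^n\xi$.

By Propositions \ref{P:basic} and \ref{P:null-germs},
$$\kappa=\sum_{i,j}a_i\epsilon_j[X'_{ij}],$$
where the stabilizers of the $X'_{ij}$ have order less than $r$. This combination has the same class as $r^n\xi$, so it is null by Proposition \ref{P:additive}. It vanishes by induction on $r$. Hence $r^n\xi=0$. \qed

\subsection{Surjectivity}\label{SS:surjective}

\begin{lemma}\label{L:realize}
Let $G$ have order $r$, and let $\sigma(Y)$ be a split germ for $G$. There is a combination $\xi$ of $n$-dimensional orbifolds representable over $Y\times BG$ such that $\gamma_G(\xi)=\gamma_G(\sigma(Y))$.
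\end{lemma}

\begin{proof}
Choose an adapted line bundle $A$. Let $X_j$ be a general standard cover of $\PP(N\oplus\cO)$ for $A^j\otimes\cO(1)$. A point of $\PP(N\oplus\cO)$ with stabilizer $G$ lies on the zero section or on $\PP(N)$. As in the proof of Proposition \ref{P:basic}, no point of $X_j$ over $\PP(N)$ has stabilizer $G$.

On the zero section the line bundle restricts to $A^j$. The preimage of the zero section is therefore $Y_j\times BG$, with $Y_j$ a standard cover of $Y$ for $A^j$. Its normal bundle is the pullback of $N$. By \eqref{E:top} we get $\gamma_G(X_j)=\gamma_G(\sigma(Y_j))$.

Proposition \ref{P:degree} and Lemma \ref{L:sections}, applied over $\fB_t$, show that $\sum_j\epsilon_j\gamma(Y_j)=r^n\gamma(Y)$. Here we use that the product of a null combination with a variety is null. By \eqref{E:split} we may take $\xi=r^{-n}\sum_j\epsilon_j[X_j]$.
\end{proof}

By Proposition \ref{P:varieties}(2) and \eqref{E:split}, the elements $\gamma_G(\sigma(Y))$ span $C_n(G)^{\Aut(G)}$. For the combination $\xi$ of the lemma, $\gamma_{G'}(\xi)=0$ unless $G'$ embeds in $G$. Induction on $|G|$ shows that the image of $\gamma$ contains each summand $C_n(G)^{\Aut(G)}$. \qed

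\subsection{The representable case}\label{SS:rep}
An orbifold is representable over $B\Gamma$ if and only if $\phi$ is injective in all its types. Every orbifold and degeneration used above is representable either over one of the given orbifolds, or over $BG$ with its torsor induced by a homomorphism $\phi$ occurring in the given data. So both arguments stay within the representable class. This completes the proof of Theorem \ref{T:general}. \qed

\section{Generators}\label{S:generators}

\subsection{Global quotients}
An orbifold representable over $BG$ is the quotient of a variety by $G$. The classes constructed in Lemma \ref{L:realize} are combinations of such orbifolds, and they span $\omega_n$. This proves Theorem \ref{T:generators}(1).

\subsection{Toric stacks}
We use the stacky fans of \cite{BCS}. Such a fan consists of a finitely generated abelian group $\Lambda$, a simplicial fan in $\Lambda_\QQ$, and an element of $\Lambda$ over each ray. The stabilizer of the fixed point attached to a maximal cone is isomorphic to the quotient of $\Lambda$ by the elements over the rays of that cone. All stabilizers are abelian.

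\begin{lemma}\label{L:toric}
Let $G$ be abelian of order $r$, and let $Y$ be a product of projective spaces. Let $N=\bigoplus_{k=1}^c\chi_k\otimes L_k$, with nontrivial characters $\chi_k$ of $G$ and line bundles $L_k$ on $Y$. There is a projective toric stack whose stabilizers have order at most $r$, and in which the locus of order $r$ is $Y\times BG$, with normal bundle $N$.
\end{lemma}

\begin{proof}
For $c=0$ take $Y\times BG$. Otherwise consider the toric variety $\PP(\bigoplus L_k\oplus\cO)$, with cocharacter lattice $\Lambda_0$. The group $G$ acts on it through the torus. The quotient stack has the same fan and ray generators, in the group
$$\Lambda=\{(x,g)\in(\Lambda_0)_\QQ\times G\ :\ \exp(2\pi ix)\text{ is the image of }g\}.$$
Every maximal cone has stabilizer $G$. Let $b_0$ be the generator belonging to the divisor $\PP(N)$. The cones not containing $b_0$ describe the total space of $N$ over $Y\times BG$. Call a maximal cone of this original fan \emph{bad} if it contains $b_0$.

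In the chart of a bad cone, the equation of $\PP(N)$ has character $\chi_k^{\pm1}\neq1$ for some $k$. Hence some $v\in\Lambda$ has image $\sum a_bb$ in $\Lambda_\QQ$, where $b$ runs over the generators of the cone, $0\le a_b<1$ and $a_{b_0}>0$. Perform the star subdivision at $v$, and take $v$ as the new generator. If $v$ lies over the ray of $b_0$, this simply replaces $b_0$ by $v$.

Each maximal cone affected by the subdivision contains $b_0$. It is replaced by cones whose stabilizer orders are obtained from its own by multiplying by the nonzero $a_b$, so they are smaller than $r$. The other cones are unchanged, and projectivity is preserved. After finitely many such steps no bad cone remains.

At that point the only maximal cones with stabilizer of order $r$ are those of the total space of $N$. Stabilizers can only grow under specialization, so all points with stabilizer of order $r$ lie in this total space. There they form the zero section.
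\end{proof}

\begin{proof}[Proof of Theorem \ref{T:generators}(2)]
Toric stacks have $\gamma_G=0$ for nonabelian $G$. Conversely let $G$ be abelian. By Remark \ref{R:basis} and \eqref{E:split}, the values of $\gamma_G$ on the germs of Lemma \ref{L:toric} span $C_n(G)^{\Aut(G)}$. By \eqref{E:top}, the toric stacks of that lemma have the same values of $\gamma_G$. Their other nonzero Chern numbers belong to abelian groups of smaller order. By induction on $|G|$, the images of toric stacks span the sum of the $C_n(G)^{\Aut(G)}$ over all abelian $G$. The injectivity of $\gamma$ finishes the proof.
\end{proof}

For example, an effective orbifold curve with coarse genus $g$ and orbifold points of orders $r_1,\dots,r_k$ has class $(1-g-k)[\PP^1]+\sum_i[\PP(1,r_i)]$.

\subsection{Varieties with a group action}

\begin{proof}[Proof of Theorem \ref{T:equivariant}]
Apply Theorem \ref{T:general} to $\omega_n^{\rep}(B\Gamma)$. Let $X=[U/\Gamma]$, and let $\phi:G\to\Gamma$ be injective with image $H$. The part of $X^G$ belonging to the conjugacy class of $\phi$ is the quotient of $U^H$ by the centralizer of $H$. Up to the order of this centralizer, its Chern numbers are those of $U^H$ with its normal bundle. By Proposition \ref{P:varieties} and Remark \ref{R:basis}, these identify the sum of the $C_t$ with given $\phi$, over all $n$, with $\mathbb M_H$.

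The orbits of $\Aut(G)$ on conjugacy classes of injections $\phi$ correspond to conjugacy classes of subgroups $H\simeq G$. The stabilizer of the class of $\phi$ is the image of $N_\Gamma(H)$ in $\Aut(G)$. Thus the right hand side of Theorem \ref{T:general} becomes $\prod_{(H)}(\mathbb M_H)^{N_\Gamma(H)}$. The map is multiplicative because fixed loci commute with products.
\end{proof}

\begin{remark}
Linear actions on projective spaces do not generate $\omega_*^\Gamma$, even for $\Gamma=\ZZ/3$ and in dimension one. A nontrivial action on $\PP^1$ has two fixed points with opposite weights, whereas a group automorphism of order $3$ of an elliptic curve has three fixed points with the same weight.
\end{remark}

\section{Degree $0$ Donaldson--Thomas invariants}\label{S:DT}

\subsection{Setup}\label{SS:DT}
Let $X$ be an effective orbifold of dimension three. It is a projective stack in the sense of \cite{Kresch}. The degree of a zero-dimensional closed substack is the sum of its lengths in \'etale charts, each divided by the order of the stabilizer. The Hilbert scheme $\Hilb^a(X)$ of substacks of degree $a\in\QQ_{\geq0}$ is proper and carries a virtual class \cite{Zhou}. Put
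$$\DT(X)=\sum_aq^a\deg\,[\Hilb^a(X)]^{\mathrm{vir}},$$
where components of nonzero virtual dimension contribute zero. The constant term is $1$, so $\log\DT(X)$ lies in the vector space $\mathbb S=\bigcup_eq^{1/e}\QQ[[q^{1/e}]]$.

For a smooth divisor $D\subset X$, Zhou defines relative invariants, which form a series $\DT(X,D)$ of the same kind. We use his degeneration formula \cite{Zhou} for zero-dimensional substacks: for an effective double point degeneration,
\begin{equation}\label{E:DT}
\DT(X)=\DT(X_1,D)\,\DT(X_2,D).
\end{equation}

\subsection{Additivity}
The following argument is the one given for varieties in \cite{LP}.

\begin{lemma}\label{L:DT}
There is a linear map $\omega_3\to\mathbb S$ which sends each effective orbifold $X$ to $\log\DT(X)$.
\end{lemma}

\begin{proof}
Send noneffective connected orbifolds to zero. By Lemma \ref{L:effective} it suffices to consider an effective degeneration. Let $P=\PP(N_{D/X_1}\oplus\cO)$, and let $D_i\subset P$ be the section with normal bundle $N_{D/X_i}^\vee$. Apply \eqref{E:DT} to the deformations to the normal cone of $D\subset X_i$ and of $D_1\subset P$. This gives
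\begin{align*}
\DT(X_i)&=\DT(X_i,D)\,\DT(P,D_i),\\
\DT(P)&=\DT(P,D_1)\,\DT(P,D_2).
\end{align*}
Together with \eqref{E:DT} we get $\DT(X)\DT(P)=\DT(X_1)\DT(X_2)$.
\end{proof}

\subsection{End of proof}

\begin{proof}[Proof of Theorem \ref{T:DT}]
(1) Compose the averaging map $\bigoplus C_3(G)\to\bigoplus C_3(G)^{\Aut(G)}$ with $\gamma^{-1}$ and with the map of Lemma \ref{L:DT}. Let $F_{G,V,p}$ be the image of the basis vector dual to the monomial $p$. The formula then holds by linearity. Only faithful $V$ occur in it, since $X$ is effective.

(2) For varieties one has $\DT(X)=M(-q)^{\int(c_3-c_1c_2)}$ by \cite{Li-DT,LP}. The three Chern numbers of threefolds are linearly independent, so this determines the terms of (1) with $G=1$. For $G\neq1$ the stack $X^G_V$ is finite over the orbifold points. Its degree is a sum of contributions, each depending only on $G_x\subset\GL_3$. Collecting the contributions of a point $x$ defines $\Phi_{G_x}$.

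(3) By Theorem \ref{T:generators}(2), $[X]$ is a combination of toric stacks. By Lemma \ref{L:effective} we may discard the noneffective ones. Now apply Lemma \ref{L:DT}.
\end{proof}

\appendix
\section{Standard facts on orbifolds}\label{A:stacks}

\subsection{Local structure}\label{SS:local}
Let $x$ be a point of an orbifold $X$, with stabilizer $H$. \'Etale locally on $\bar X$ one has $X=[U/H]$ with $U$ smooth and affine \cite[Lemma 2.2.3]{AV}. In such a chart
$$X^G=\Big[\coprod_{\iota:G\hookrightarrow H}U^{\iota(G)}\Big/H\Big],$$
so $X^G$ is smooth and finite over $X$.

If $H$ has the largest order among the stabilizers, the locus where this order is attained is $U^H\times BH$. It is smooth, its normal spaces have no invariants, and it is an \'etale gerbe over its smooth coarse space.

A power of any line bundle descends to the coarse space. Consequently projective bundles over an orbifold, and blowups along smooth centers, again have projective coarse spaces.

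\subsection{Transversality}\label{SS:transversality}
Transversality can be checked on an \'etale atlas of finite type. Hence Bertini's theorem for generated vector bundles holds on orbifolds. So does Kleiman's theorem \cite{Kleiman}: given morphisms from an orbifold and from a variety to $\PP^m$, a general translate of the second is transversal to the first.

\subsection{Finite covers}\label{SS:finite}
Every orbifold admits a finite surjective morphism from a scheme \cite[Proposition 2.6]{Vistoli}. This scheme is finite over the coarse space, hence projective. Replacing it by the total space of a given $\Gamma$-torsor makes that torsor trivial.

\end{document}
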